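# The Modulus of Continuity of the Volume of Hyperbolic Polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We show that the volume of a convex hyperbolic polytope, of any dimension and any combinatorial type, is a uniformly continuous function of its dihedral angles. The optimal modulus of continuity is $\delta\log(1/\delta)$ in dimension three and $\delta$ in every other dimension.*

## §1. Introduction

**1.1.** The Gauss–Bonnet formula shows that two convex hyperbolic polygons with nearly the same angles have nearly the same area, however degenerate they are. Milnor [Mi] conjectured, and Luo [Lu] proved, that in every dimension the volume of a spherical or hyperbolic simplex extends continuously to the closure of the space of dihedral angles. Luo left open the case of other convex polytopes, even in dimension three. This paper settles the hyperbolic case in all dimensions, with the best possible modulus of continuity.

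A *polytope* is the convex hull of finitely many points of $H^n$, with non-empty interior. A *ridge* is a face of codimension two, and $\theta_e(P)$ is the dihedral angle of $P$ at the ridge $e$. For $0\le\delta\le\pi$ put
$$\omega_3(\delta)=\delta\log(10/\delta),\qquad \omega_n(\delta)=\delta\quad(n\ne3).$$

**Theorem 1.1.** *Let $P,Q\subset H^n$, $n\ge2$, be combinatorially equivalent polytopes with $m$ facets. If $\theta_e(Q)\ge\theta_e(P)-\delta$ for every ridge $e$, then*
$$\operatorname{Vol}(Q)\le \operatorname{Vol}(P)+C(n,m)\,\omega_n(\delta).$$
*In particular, for every combinatorial type the volume is a function of the dihedral angles. It extends to the closure of the space of angles with modulus of continuity $C\omega_n$. There is no combinatorial type for which $\omega_n$ can be replaced by a function that is $o(\omega_n)$ at $0$.*

The closest earlier work is that of Rivin [Ri1], [Ri2]. He bounds the gradient of the volume by the Schläfli formula. From this he obtains Lipschitz extensions for $n\ge4$, and Hölder extensions of every exponent less than one for $n=3$. For general polytopes he either assumes that the angles determine the volume, or replaces the angles by the polar metric. His method also needs regularity of the boundary of the parameter space. Theorem 1.1 has no such hypotheses.

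Li and Xiang [LX] recently proved that polytopes in $H^3$ with the same combinatorics and equal angles are congruent. That statement does not compare two degenerating sequences. Guo and Luo [GL] determined where the extended volume of simplices vanishes. We make no claim about spherical polytopes, which are not determined by their angles [Sc].

**1.2.** We compare $P$ and $Q$ directly, through an inequality for scalar curvature. To state it, regard $H^n$ as the future hyperboloid in $\mathbf R^{n,1}$, and write $|N|=\sqrt{\langle N,N\rangle}$ when $\langle N,N\rangle\ge0$.

A *support vector* of a compact convex set $K\subset H^n$ is a vector $N$ with $\max_{y\in K}\langle N,y\rangle=0$. A point attaining this maximum is a *support point* of $N$. Let $\mathcal N(K)$ be the cone of support vectors, and let $K^*$ be its set of unit vectors.

For a polytope, $K^*$ is a piecewise spherical $(n-1)$-sphere, the *polar complex*. Each proper face $E$ gives a cell $E^*$, and a ridge $e$ gives an edge of length $\pi-\theta_e$. Let $g_{K^*}$ be its metric. For $\eta\ge0$, an *$\eta$-test map* is a map $\xi$ from $\mathcal N(K)$ to a Euclidean space, with $\xi(0)=0$, that is $1$-Lipschitz for the cone metric
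$$d\rho^2+(1+\eta)^{-2}\rho^2g_{K^*}.$$

Let $\|\cdot\|_1$ denote the sum of the singular values of a linear map. For a function $F$ on a Riemannian manifold and a real number $W$, put
$$\Delta_F=\Delta+\nabla F\cdot\nabla,\qquad S_F=\operatorname{Scal}-2\Delta F-|\nabla F|^2,\qquad \Theta(W)=\Big(\frac{\max(W,0)}{n(n-1)}\Big)^{n/2}.$$

An *$\eta$-filling* of a polytope $K$ consists of:

1. a smooth metric $g$ and a smooth function $F$ on $\mathbf R^n$, respectively Euclidean and constant outside a compact set;
2. a Lipschitz map $\Phi:\mathbf R^n\to\mathcal N(K)$, with $|\Phi(x)|\ge c|x|$ for some $c>0$ and all large $x$, such that $\Phi/|\Phi|$ has odd degree on large spheres;
3. a bounded measurable function $B$ such that $\|d(\xi\circ\Phi)\|_1\le B$ almost everywhere, for each $\eta$-test map $\xi$.

Its *mass* is $\int\Theta(2B-S_F-|\Phi|^2)\,dv_g$. Let $V_\eta(K)$ be the infimum of these masses.

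**Theorem 1.2.** *Every polytope $K\subset H^n$, $n\ge3$, satisfies $V_0(K)\ge\operatorname{Vol}(K)$.*

The proof combines the slicing method of Schoen and Yau [SY], in the form of Gromov's $\mu$-bubbles [Gr2], with a successive choice of slices as in Knothe [Kn]. Trace-norm conditions on maps of normals, and smooth approximations of polytopes, appear in [Br] and [Bi]. Cutting polyhedral manifolds along minimizing hypersurfaces is an idea of Gromov [Gr1]. Our treatment of singular sets adapts the blow-up idea of [BHHSZ] and [BW] and the shielding idea of [LUY].

**1.3.** Section 2 collects the tools. Section 3 deduces Theorem 1.1 from Theorem 1.2, which is proved in §4. The appendix deals with singular sets.

## §2. Preliminaries on Support Vectors and Minimizing Boundaries

### 2.1. Shrinking a Convex Set

Let $K\subset H^k$ be compact and convex. The difference of two support vectors is non-negative at one point of $K$ and non-positive at another. Hence it is orthogonal to a point of $K$, and its Lorentzian and Euclidean norms are comparable. We measure lengths in $\mathcal N(K)$ by the Lorentzian form. If $K$ has interior, the inclusion of $K^*$ in the set of spacelike vectors is a homotopy equivalence.

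Call a positively homogeneous map $T$ between cones of support vectors a *contraction* if
$$|TN|=|N|,\qquad \langle TN,TN'\rangle\ge\langle N,N'\rangle,\qquad N-TN\text{ lies in the closed future cone}.\tag{2.1}$$
Such a map does not increase lengths.

Suppose that $\sum a_\alpha N_\alpha$ is spacelike, with all $a_\alpha\ge0$. Then $\sum a_\alpha TN_\alpha$ is spacelike, and so is the segment between the two vectors. Indeed, a point of the segment in the closed future or past cone would force one endpoint into that cone. Thus contractions preserve degrees.

Let $p_t$, $0\le t\le d_K$, be a unit speed parametrization of a diameter of $K$. Put $\Pi_t=\partial_tp_t$, so that $\partial_t\Pi_t=p_t$. The slices $K_t=K\cap\Pi_t^\perp$ cover $K$. We take $\mathcal N(K_t)$ inside $\Pi_t^\perp$.

**Lemma 2.1.** *(a) If $K'\subset K$ is compact and convex, there is a contraction $\mathcal N(K)\to\mathcal N(K')$.*

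*(b) There are contractions $T_t:\mathcal N(K)\to\mathbf R\Pi_t\oplus\mathcal N(K_t)$, $0<t<d_K$, such that $\langle T_tN,\Pi_t\rangle$ is $C^1$ in $t$ and*
$$\partial_t\langle T_tN,\Pi_t\rangle=\langle T_tN,p_t\rangle\le0.$$

**Proof.** Suppose $\langle N,\cdot\rangle\le0$ on a compact convex set $K'$. Let $s$ be the minimum of $-\langle N,\cdot\rangle$ on $K'$, attained at $q$, and put $RN=N-sq$. The first-order condition for the minimum says that $RN$ supports $K'$ at $q$. Expanding $N=RN+sq$ gives
$$|RN|^2=\langle N,N\rangle+s^2,\qquad \langle RN,RN'\rangle\ge\langle N,N'\rangle.$$

For (a), apply $R$ successively to the intersections of $K$ with neighborhoods of $K'$ whose radii decrease in steps of size $\epsilon$. Each step has $s=O(\epsilon)|N|$, so the total change of $|N|^2$ is $O(\epsilon)|N|^2$. The resulting maps are asymptotically equicontinuous on bounded sets. A subsequence converges to a contraction.

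For (b), call $t$ the *height* of the points of $K_t$, and take a uniform partition $(t_j)$ of mesh $\epsilon$. To reach $K_{t_j}$, first cut $K$ from below at heights $t_1,\dots,t_j$. Then cut it from above, down to $t_j$. Apply $R$ at each step.

The function $-\langle N,\cdot\rangle$ is convex where it is non-negative. So once a moving hyperplane has passed a support point of $N$, the minimum at each subsequent step of that series is attained on the moving slice. If $N$ has a support point below $t_j$, only the first series of cuts changes it. If it has one above $t_j$, only the second series does, and the steps taken do not depend on $j$.

Keep $t_j$ in a compact subinterval of $(0,d_K)$. Moving a support point towards an endpoint of the diameter shows that each step has $s=O(\epsilon)|N|$. The vectors obtained for $t_j$ and $t_{j+1}$ therefore differ by $O(\epsilon)|N|$. With at most one exception, their difference is a multiple of a point of one of the two slices. In that case the increment of $\langle TN,\Pi\rangle$ is $\epsilon\langle TN,p\rangle+O(\epsilon^2)|N|$. A subsequential limit is locally Lipschitz in $t$ and has the stated properties. QED

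### 2.2. The Polar Complex

The polar complex of a hyperbolic polytope is CAT(1). This is due to Hodgson and Rivin [HR] in dimension three and to Charney and Davis [CD] in general. Its cells are convex and have diameter less than $\pi$. Fix $c\in K^*$. We use three consequences of triangle comparison [BH].

**(A)** Move each point at distance $r\le3$ from $c$ along its geodesic to distance $f(r)\le r$. This multiplies lengths by at most $\sup\max(|f'(r)|,\sin f(r)/\sin r)$, the supremum being over the distances that occur.

**(B)** The *logarithm* at $c$ records $\min(d(c,N),\pi)$ and the direction of $N$ at $c$. It is a $1$-Lipschitz map to the spherical suspension of the link of $c$.

**(C)** The cone $\mathcal N(K)$ is CAT(0). Let $Z_c(N,s)$, $s\ge0$, be the unit speed ray from $N$ asymptotic to $\mathbf R_{\ge0}c$. It is $1$-Lipschitz in each variable, and
$$|Z_c(N,s)|^2=|N|^2+2s\,b_c(N)+s^2,\qquad b_c(N)=|N|\cos\min\{d(c,N/|N|),\pi\}.\tag{2.2}$$

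**Lemma 2.2.** *Let a hyperplane with unit normal $\Pi$ cut a polytope $K$ into polytopes $K^-$ and $K^+$, with $\Pi$ pointing out of $K^-$. There are $1$-Lipschitz maps $\psi^\pm:K^*\to(K^\pm)^*$ of odd degree such that*
$$b_\Pi(\psi^-N)=-b_{-\Pi}(\psi^+N).$$

**Proof.** The unit support vectors in $\mathbf R^{n,1}$ of the section $K^-\cap K^+$ form a spherical suspension $X$ with poles $\pm\Pi$. Let $U^\pm=X\cap(K^\pm)^*$. Let $A^\pm\subset K^*$ consist of the vectors with a support point in $K^\pm$. Then
$$(K^\pm)^*=A^\pm\cup U^\pm,\qquad X=U^-\cup U^+,\qquad A^-\cap A^+=U^-\cap U^+=A^\pm\cap U^\pm.$$

The logarithm at $\Pi$ maps $(K^-)^*$ to $X$. It is the identity on $U^-$, since each point of $U^-$ shares a cell with $\Pi$. A geodesic from $\Pi$ to a point of $A^-$ follows a meridian until it meets $U^+$, and $U^+$ contains the rest of that meridian. Hence the logarithm sends $A^-$ into $U^+$.

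Define $\psi^+$ to be this logarithm on $A^-$ and the identity on $A^+$. It does not increase lengths. Over the non-empty open set $(K^+)^*\setminus U^+$ it is a homeomorphism, so its degree is odd. Define $\psi^-$ symmetrically. For $N\in A^-$, both sides of the required identity equal $\langle\psi^+N,\Pi\rangle$. The case $N\in A^+$ is symmetric. QED

### 2.3. Some Results from Geometric Measure Theory

On a Riemannian $k$-manifold, let $P_F$ be the perimeter weighted by $e^F$. A set $\Omega$ is *$\Lambda$-minimizing* if no compactly supported change $\Omega'$ lowers $P_F$ by more than $\Lambda\operatorname{Vol}(\Omega\triangle\Omega')$. We use the following standard facts; see [Ma, Part III], and [Mo] for the Riemannian setting.

**Theorem 2.3.** *$\Lambda$-minimizing sets are compact in $L^1_{\rm loc}$. The area of the boundary in a small ball of radius $r$ centered on it is comparable to $r^{k-1}$, with constants depending only on $\Lambda$ and the local geometry. The boundary is $C^{1,\alpha}$ outside a closed set of Hausdorff dimension at most $k-8$, and it is regular wherever a ball touches it from one side. If $\Lambda$-minimizing sets converge, their boundaries are eventually regular and converge in $C^1$ near each regular point of the limit.*

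This applies to local minimizers of
$$P_F(\Omega)+\int_\Omega h\,e^F.\tag{2.3}$$
On the regular boundary, with outer normal $\nu$ and mean curvature $H$, one has $H+\partial_\nu F=-h$. The regular boundary is $C^2$ if $h$ is Lipschitz, and smooth if $h$ is smooth.

There is also a constant $C$, depending only on the local geometry, such that for small $r$:

**(2.4)** *A ball of radius $r$ on which $h<-C/r$ lies in $\Omega$. A ball of radius $r$ on which $h>C/r$ is disjoint from $\Omega$.*

To see this, add or remove the ball. Estimate the change in perimeter by the divergence theorem, using the radial field whose length is the distance from the center divided by $r$.

### 2.4. Tools for Constructing Fillings

Suppose $M(x,u_1,\dots,u_j)$ is $L_0$-Lipschitz in $x$ and $L_i$-Lipschitz in the real variable $u_i$. For Lipschitz functions $u_i(x)$, mollifying $M$ gives
$$\|d\,M(x,u(x))\|_1\le nL_0+\sum L_i|\nabla u_i|\quad\text{almost everywhere}.\tag{2.5}$$

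**Lemma 2.4.** *For large $L$ there are $\ell=O(L^{-1}\log L)$ and smooth non-decreasing functions $v,s$ on $\mathbf R$, with derivatives supported in $(-\ell,0)$, such that $s$ rises from $0$ to $3L$, $v'\le\min(s,L)$, and*
$$2v''-2s'+s^2-v'^2\ge L(s-v')-C,$$
*where $C$ is independent of $L$.*

**Proof.** Rescale the variable by $L$, and put $a=v'/L$ and $b=(s-v')/L$. The requirement becomes $-2b'+b(b+2a)\ge b-CL^{-2}$. First raise $a$ from $0$ to $1$, keeping $b=0$. Next raise $b$ from $0$ to $2$, with $b'\le b/2+L^{-2}$; this takes length $O(\log L)$. Finally lower $a$ to $0$, with $a+b=3$ and $|a'|\le1$. QED

**Lemma 2.5.** *Let $(g,F,\Phi,B)$ be an $\eta$-filling of $K$. Suppose $v$ is bounded and Lipschitz, $q$ is bounded, and $2\Delta_Fv-|\nabla v|^2\ge q$ in the sense of distributions. Then*
$$V_\eta(K)\le\int\Theta(2B-S_F-q-|\Phi|^2)\,dv_g.$$

**Proof.** The function $y=e^{-v/2}$ satisfies $-4\Delta_Fy\ge qy$. For $y_\tau=e^{\tau\Delta_F}y$ we have
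$$S_{F+2\log y_\tau}=S_F-4\Delta_Fy_\tau/y_\tau\ge S_F+e^{\tau\Delta_F}(qy)/y_\tau.$$
The last term is uniformly bounded and tends to $q$ in $L^1_{\rm loc}$ as $\tau\to0$. For fixed $\tau$, the function $\log y_\tau$ and its derivatives are bounded. Since $|\Phi|\to\infty$, we can cut it off far out without changing the mass. QED

## §3. A Proof of Theorem 1.1 Assuming Theorem 1.2

**3.1.** The case $n=2$ follows from the Gauss–Bonnet formula, so let $n\ge3$. We need three propositions.

**Proposition 3.1.** *Under the hypotheses of Theorem 1.1, if $0<\delta\le\delta_0(n,m)$, then $V_\eta(Q)\le\operatorname{Vol}(P)$ for $\eta=C(n,m)\delta$.*

**Proposition 3.2.** *If a hyperplane cuts $K$ into polytopes $K^-$ and $K^+$, then $V_\eta(K)\ge V_\eta(K^-)+V_\eta(K^+)$.*

**Proposition 3.3.** *Let $K$ be a polytope of diameter at most $5$. Let $w_1\ge\dots\ge w_n$ be the semi-axes of its John ellipsoid in a Klein model centered at a point of $K$. Then*
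$$V_\eta(K)\ge\operatorname{Vol}(K)-C(n)\,\eta\,w_1\cdots w_{n-2}.$$

### 3.2. A Proof of Theorem 1.1

Volumes of polytopes with $m$ facets are bounded, so we may assume that $\delta$ is small. The case $\delta=0$ follows by a limit. By Proposition 3.1 it suffices to show, for small $\eta$, that
$$V_\eta(Q)\ge\operatorname{Vol}(Q)-C(n,m)\,\omega_n(\eta).\tag{3.1}$$

Fix an interior point $o$ of $Q$. Let $x$ be a farthest point from $o$, at distance $R$. If $R>2$, cut $x$ off by the hyperplane perpendicular to $[o,x]$ at distance $1$ from $x$. A point of the removed cap at distance $r$ from this line satisfies $\cosh r\cosh(R-1)\le\cosh R$. Hence the cap has diameter at most $5$.

Repeat with the remaining polytope. The points $x$, together with $o$, are $1$-separated. So the process ends, and it gives pieces of diameter at most $5$ indexed by these points.

On each line joining two vertices of $Q$, mark points at unit spacing. By Carathéodory's theorem and the thinness of triangles, each piece lies within distance $C(n)$ of a marked point. Each marked point serves for at most $C(n)$ pieces.

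For a marked point, let $\tau$ be its distance from the nearest orthogonal projection of a vertex of $Q$ onto its line. In the Klein model centered at the marked point, all vertices lie within Euclidean distance $1/\cosh\tau$ of the line, and hence so does $Q$. The corresponding pieces therefore have $w_2\le Ce^{-\tau}$. By Proposition 3.3 and $V_\eta\ge0$, each such piece $K$ satisfies
$$\operatorname{Vol}(K)-V_\eta(K)\le C\min\big(e^{-(n-1)\tau},\ \eta e^{-(n-3)\tau}\big).$$
At most $C(n,m)$ marked points have $\tau$ in a given unit interval. Summing, and using Proposition 3.2, gives (3.1).

It remains to prove sharpness. Along a family of homothetic polytopes in the Klein model, the angles are smooth and the volume has non-zero derivative. So no modulus $o(\delta)$ is possible.

Now let $n=3$, and fix any combinatorial type. Realize it in the closed Klein ball with the origin in its interior and exactly one vertex $q$ on the sphere. Let $P_s$ be its image under scaling by $1-s$. The angles are smooth up to $s=0$. The edges at $q$ have length $\frac12\log(1/s)+O(1)$, and the other edges have bounded length.

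Let $b(s)$ be the sum of the exterior dihedral angles at $q$, so $b(0)=2\pi$. The tangent cone at $q$ contains a round cone of angular radius $c\sqrt s$. Its polar polygon therefore has perimeter $b(s)\le2\pi\cos(c\sqrt s)$. Thus $b'(0)<0$, and the Schläfli formula [Mi] gives
$$\frac{d}{ds}\operatorname{Vol}(P_s)=\tfrac14b'(0)\log(1/s)+O(1).$$
The angles of $P_s$ and $P_{2s}$ differ by $O(s)$, while their volumes differ by at least $c's\log(1/s)$. QED

### 3.3. A Proof of Proposition 3.1

*Step 1. A map on the graph of $P^*$.* Each edge of $Q^*$ is at most $\delta$ longer than the corresponding edge of $P^*$. In (A), take $f=0$ on $[0,2\delta]$, $f(r)=r$ for $r\ge1$, and $f$ linear in between. Extended by the identity, the resulting map multiplies lengths by at most $1+3\delta$ and moves points by at most $2\delta$.

Apply such maps $m$ times, centering the $i$-th at the current image of the $i$-th vertex. When the center is an endpoint of an edge, a portion of its current image of length at least $2\delta$, or the whole image, is collapsed. For small $\delta$, the final image of each edge has length at most $(1+3\delta)^m$ times its length in $P^*$.

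Parametrize these images at constant speed. This gives a map $\varphi$ from the graph of $P^*$ to $Q^*$ that multiplies lengths by at most $1+C\delta$. It sends each edge into the $2m\delta$-neighborhood of the corresponding edge.

*Step 2. A map outside $P$.* For each face $E$ of dimension at most $n-3$, choose a point $c_E$ of its cell in $Q^*$ such that the cell lies within $\pi/2$ of $c_E$. One may normalize the shortest vector in the convex hull of the cell.

Fix $\epsilon>0$. Let $\rho_i$ be the distance to the $i$-skeleton of $P$, and put $\rho=\rho_{n-3}$. Choose radii
$$1\gg R_0\gg r_0\gg R_1\gg\dots\gg R_{n-3}\gg r_{n-3},$$
and functions $t_i\in[0,1]$ of $\rho_i$, equal to $1$ for $\rho_i\le r_i$ and to $0$ for $\rho_i\ge R_i$, with $|\nabla t_i|\le\epsilon/\rho_i$. Take $R_i$ so small that the following holds. If $\rho_{i-1}(z)\ge r_{i-1}/2$ (no condition for $i=0$) and $\rho_i(z)\le2R_i$, then there is a unique $i$-face $E_i$ within $2R_i$ of $z$, and every face within $2R_i$ of $z$ contains $E_i$.

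For $x\notin P$, let $r$ be its distance from $P$, $z$ its nearest point in $P$, and $\nu\in P^*$ the unit vector at $z$ pointing to $x$. Define $N(x)\in Q^*$ as follows.

Let $j$ be the least index with $\rho_j(z)<r_j$, and start at $c_{E_j}$. If there is no such index, put $j=n-2$; then $\nu$ lies on the graph, and we start at $\varphi(\nu)$. For $i=j-1,\dots,0$, whenever $t_i(z)>0$, move the current point the fraction $t_i(z)$ of the way to $c_{E_i}$.

The starting point and the centers used before step $i$ lie within $\pi/2+2m\delta$ of $c_{E_i}$. By spherical comparison, for small $\alpha$ a geodesic of length at most $2$ with endpoints within $\pi/2+\alpha$ of a point stays within $\pi/2+2\alpha$ of it. Inductively, each move starts within $\pi/2+C\delta$ of its center. By (A) it multiplies lengths by at most $1+C\delta$. It has speed at most $2$ in $t_i$.

A move with $t_i=1$ erases all earlier moves, so the formula at a point remains valid nearby. Thus $N$ is locally Lipschitz. For a suitable $\eta=C(n,m)\delta$, it has speed at most $1+\eta$ in $\nu$ over the ridges. It is independent of $\nu$ over faces of smaller dimension.

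The map $N$ has odd degree on each level set of $r$. To check this, deform $\varphi$ within the neighborhoods of Step 1 to the restriction of a cell-preserving homeomorphism $\varphi_0:P^*\to Q^*$. The construction applies throughout the deformation. At its end, $N(x)$ and $\varphi_0(\nu)$ lie in a common cell, so the two maps are homotopic. Finally, the Gauss map $\nu$ has degree $\pm1$.

*Step 3. A weight.* Let $M_a=\{r\le a\}$, where $0<a<r_{n-3}$. On $M_a\setminus P$ we have $|\nabla(t_i\circ z)|\le2\epsilon/\rho$. There is a constant $C_P$, independent of $a$ and $\epsilon$, such that
$$\int_{\partial M_a}\frac{y^2}{\rho}\le C_P\int_{M_a}(|\nabla y|^2+y^2).\tag{3.2}$$
Indeed, these domains are uniformly Lipschitz, and the $(n-3)$-skeleton lies in finitely many subspaces of codimension three. Sobolev extension and Hardy's inequality bound $\int y^2/\rho^2$ by the right side. Then apply the divergence theorem to $y^2X/\rho$, where $X$ is the radial field from an interior point of $P$.

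Let $y>0$ be the first eigenfunction of $-4\Delta$ on $M_a$ with boundary condition $2\partial_ry=5n\epsilon y/\rho$. It is $C^1$ up to the $C^{1,1}$ boundary [Gri, §2.4]. By (3.2), its eigenvalue is at least $-C_P'\epsilon$ for small $\epsilon$. Thus $F=2\log y$ satisfies
$$S_F\ge-n(n-1)-C'_P\epsilon.$$
For some $a'<a$, it is smooth near $M_{a'}$ and satisfies $\partial_rF\ge4n\epsilon/\rho$ near $\partial M_{a'}$.

*Step 4. The filling.* Identify $H^n$ with $\mathbf R^n$ by exponential coordinates at an interior point of $P$. Extend the metric and $F$ from a neighborhood of $M_{a'}$ so that they are Euclidean and constant at infinity.

Evaluate the functions $v,s$ of Lemma 2.4 at $r-a'$. Put $\Phi=sN$ on $M_{a'}$, with value $0$ where $s=0$. Outside $M_{a'}$, extend $\Phi$ to be homogeneous of degree one along rays.

The angle coordinate of $\nu$ over a ridge has gradient of length $1/\sinh r\le\Delta r$, and $\Delta r\ge0$ almost everywhere outside $P$. By (2.5), applied locally, we may take $B=s'+s\Delta_Fr$ on the layer $a'-\ell\le r\le a'$. Take $B=0$ further in, and $B=CL$ outside $M_{a'}$.

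Apply Lemma 2.5 with $q=2v''-v'^2+2v'\Delta_Fr$. On the layer, for large $L$,
$$S_F+q+|\Phi|^2-2B\ge(L-2\Delta_Fr)(s-v')-C\ge-C.$$
Outside $M_{a'}$ the left side is at least $9L^2-CL>0$. These constants do not depend on $L$. Letting $L\to\infty$ gives
$$V_\eta(Q)\le\Theta\big(n(n-1)+C_P'\epsilon\big)\operatorname{Vol}(M_a).$$
Now let $a\to0$ and then $\epsilon\to0$. QED

### 3.4. A Proof of Proposition 3.2

Take an $\eta$-filling of $K$. Extend the maps of Lemma 2.2 homogeneously, and put $h=b_\Pi(\psi^-\Phi)$. This function is Lipschitz. Since the degrees are odd, it is unbounded above and below.

Taking a limit of minimizers in large balls gives a local minimizer $\Omega$ of (2.3) in $\mathbf R^n$. By (2.4), $h\le C$ on $\Omega$ and $h\ge-C$ on its complement. In particular the density estimates of Theorem 2.3 are uniform along $\partial\Omega$.

Let $d=-\operatorname{dist}(\cdot,\mathbf R^n\setminus\Omega)$. A nearest boundary point to a point of $\Omega$ is regular, and there $H+\partial_\nu F=-h$. The tensor $\operatorname{Ric}-\nabla^2F$ is bounded. Laplacian comparison therefore gives
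$$\Delta_Fd\ge-h-C|d|\quad\text{on }\{-1<d<0\}$$
in the sense of distributions.

Evaluate $v,s$ of Lemma 2.4 at $d$, and set
$$\Phi^-=Z_\Pi(\psi^-\Phi,s).$$
Since $s$ is bounded, $\Phi^-$ has linear growth and odd degree. On $\{d<-\ell\}$ it equals $\psi^-\Phi$, and we take $B^-=B$. Elsewhere, (C) and (2.5) allow $B^-=C+s'$, with $C$ independent of $L$.

Apply Lemma 2.5 with $q=2v''-v'^2-2v'(h+C\ell)$. On $\{d\ge-\ell\}$, formula (2.2) and Lemma 2.4 give
$$S_F+q+|\Phi^-|^2-2B^-\ge|\Phi|^2+(L+2h)(s-v')-C\log L.$$
Here $h\ge-C$. For large $L$ the right side is positive off $\Omega$.

On the layer $\{-\ell\le d<0\}$ it is at least $-C\log L$, and it is positive outside a ball of radius $C\sqrt{\log L}$. By the density estimates, the part of the layer in that ball has volume $O(\ell(\log L)^{n/2})$. Its contribution to the mass tends to zero. Hence
$$V_\eta(K^-)\le\int_\Omega\Theta(2B-S_F-|\Phi|^2)\,dv_g.$$

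The complement of $\Omega$ is a local minimizer for $-h=b_{-\Pi}(\psi^+\Phi)$. The same argument bounds $V_\eta(K^+)$ by the integral over the complement. Add the two inequalities. QED

### 3.5. A Proof of Proposition 3.3

All constants in this proof depend only on $n$. Put $a=C_1\eta/w_{n-1}$, with $C_1$ to be chosen. The volume of $K$ is comparable to $w_1\cdots w_n$. So the assertion is trivial unless $a\le cw_n$, where $c$ is as small as we wish.

Let $y\in H^n$ be the center of the John ellipsoid. Let $e$ be a unit normal to the hyperplane containing its $n-1$ longest axes. Shrink $K$ about $y$, in the Klein model, by the ratio $1-C_2a/w_n$, and call the result $K_0$. For $N\in K_0^*$ write
$$N=fy+\langle N,e\rangle e+N^\top,\qquad f=-\langle N,y\rangle.$$
Since $K_0$ contains the John ellipsoid scaled by $1/2$,
$$w_n\le Cf,\qquad w_{n-1}|N^\top|\le Cf.\tag{3.3}$$
We compose three maps of odd degree.

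First, consider the convex set
$$K_1=\{x:\langle N+ay,x\rangle\le0\text{ for all }N\in K_0^*\}=\{x:\sinh d(x,K_0)\le a\cosh d(x,y)\}.$$
It lies within $Ca$ of $K_0$, so $K_1\subset K$ if $C_2$ is large. Lemma 2.1(a) gives a map $K^*\to K_1^*$ that does not increase lengths.

Second, each $N+ay$ supports $K_1$ at the point where a normal ray of $K_0$ in direction $N$ leaves $K_1$. The map $N\mapsto(N+ay)/|N+ay|$ is a $C^1$-small perturbation of the identity. It is therefore a bi-Lipschitz embedding of the sphere $K_0^*$ in the sphere $K_1^*$, and hence onto. Since $|N+ay|^2=1-2af-a^2$, it multiplies lengths at $N$ by $1+af+O(a^2)$. By (3.3), its inverse multiplies them by at most $1-af/2$.

Third, let $AN=N+2\eta\langle N,e\rangle e$. This carries $\mathcal N(K_0)$ onto $\mathcal N(K_2)$, where $K_2$ is the projective image of $K_0$ under $A^{-1}$. Let $X$ be a unit tangent vector to a curve in $K_0^*$ at $N$, and let $q$ be a support point of $N$. Then $X$ and $N$ are orthonormal in $q^\perp$, so
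$$\langle X,e\rangle^2+\langle N,e\rangle^2\le1+\langle q,e\rangle^2\le1+Cw_n^2.$$
Also $1-\langle N,e\rangle^2\le|N^\top|^2$, and $|N^\top|$ is bounded. By (3.3), the map $N\mapsto AN/|AN|$ multiplies the length of $X$ by
$$1+2\eta\big(\langle X,e\rangle^2-\langle N,e\rangle^2\big)+O(\eta^2)\le1-\eta+C\eta f/w_{n-1}.$$

If $C_1$ is large, the composite $K^*\to K_2^*$ is $(1+\eta)^{-1}$-Lipschitz. Its homogeneous extension turns an $\eta$-filling of $K$ into a $0$-filling of $K_2$ with the same mass. Theorem 1.2 gives
$$V_\eta(K)\ge\operatorname{Vol}(K_2)\ge(1-C\eta-Ca/w_n)\operatorname{Vol}(K),$$
which implies the assertion. QED

## §4. A Proof of Theorem 1.2

We show that a counterexample would descend, one dimension at a time, to a violation of the inequality between the arithmetic and geometric means.

**4.1.** Let $0\le k\le n$. Consider the following data:

- a polytope $K\subset H^k$, finitely many $N_\alpha\in\mathcal N(K)$, and future timelike vectors $p^1,\dots,p^{n-k}\in\mathbf R^{k,1}$;
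- a non-empty Riemannian $k$-manifold $\Sigma$ with compact boundary, possibly disconnected or incomplete;
- smooth functions $F$, $a_\alpha\ge0$ and $\lambda_1,\dots,\lambda_{n-k}>0$ on $\Sigma$, and a continuous function $W\ge0$.

Put
$$\Phi=\sum a_\alpha N_\alpha,\qquad \Psi=\Phi+\sum\lambda_ip^i,\qquad \mathcal D=\sup_\xi\Big\|\sum da_\alpha\otimes\xi(N_\alpha)\Big\|_1,$$
where $\xi$ runs over $0$-test maps. Define the continuous function
$$I=S_F+\langle\Psi,\Psi\rangle-2\mathcal D-\sum_i\big(|\nabla\log\lambda_i|^2+\lambda_i^2\langle p^i,p^i\rangle\big)+W.\tag{4.1}$$
Write $I[\kappa]$ for the same expression with every $a_\alpha$ replaced by $\kappa a_\alpha$.

The data form a *$k$-system* if (a) and (b) below hold, together with (c) and (d) when $k\ge1$.

**(a)** $I>0$.

**(b)** $\displaystyle\int_\Sigma\Theta(W)\prod\lambda_i^{-1}<\int_K\prod(-\langle y,p^i\rangle)\,dy$, with unweighted Riemannian measures.

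**(c)** There is a compactly supported smooth $\chi:\Sigma\to[0,1]$, equal to $1$ near $\partial\Sigma$, with $\Phi$ spacelike on its support. There is $c>0$ such that $I[\kappa]\ge c\kappa^2$ on this support for all $\kappa=(1-\sigma\chi)^{-1}$, $0\le\sigma<1$. The map $\Phi$ from $\partial\Sigma$ to the spacelike vectors has odd degree. For $k=1$ this means that each of the two components has an odd number of preimages.

**(d)** There is a compact $\Sigma_0\subset\Sigma$ such that every unit speed piecewise smooth path that starts on $\partial\Sigma$ and leaves $\Sigma_0$ has a subarc with the following properties. All $a_\alpha$ vanish on it, and the inequality $-4y''\ge(I-W-k)y$ has no positive solution on it.

Condition (c) lets us prescribe where a slice meets the boundary. Condition (d) keeps the last slice away from the singular sets of the earlier ones.

**Proposition 4.1.** *If a $k$-system exists and $k\ge1$, then a $(k-1)$-system exists.*

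### 4.2. A Proof of Theorem 1.2

Suppose a $0$-filling $(g,F,\Phi_0,B)$ has mass less than $\operatorname{Vol}(K)$. Let $\Sigma$ be a large closed ball. Partition the image of a slightly larger ball into finitely many small Borel sets $U_\alpha$, and choose $N_\alpha\in U_\alpha$. For a mollifier $\zeta$, put
$$a_\alpha=\zeta*\mathbf 1_{\Phi_0^{-1}(U_\alpha)}.$$

Take the radius of $\zeta$ small, and the diameters of the $U_\alpha$ much smaller. Then $\sum a_\alpha\xi(N_\alpha)$ is $C^1$-close to $\zeta*(\xi\circ\Phi_0)$, uniformly in $\xi$. Thus $\mathcal D\le\zeta*B+o(1)$, and $\Phi\to\Phi_0$ uniformly. So we can choose $W$ satisfying (a) and (b).

Choose $\chi$ with bounded gradient and with support in the outer shell of width one. There $|\Phi|$ is large, and
$$I[\kappa]\ge\kappa^2(|\Phi|^2-C|\Phi|-C).$$
This gives (c), and (d) holds with $\Sigma_0=\Sigma$. We have an $n$-system.

By Proposition 4.1 there is a $0$-system. Now $K$ is a point $y$, and $p^i=v_iy$ with $v_i>0$. At any point of $\Sigma$, condition (a) reads
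$$W>\sum_{i\ne j}\lambda_iv_i\lambda_jv_j\ge n(n-1)\Big(\prod_{i=1}^n\lambda_iv_i\Big)^{2/n}.$$
Hence $\Theta(W)\prod\lambda_i^{-1}>\prod v_i$, contrary to (b). QED

### 4.3. A Proof of Proposition 4.1

*Step 1. The potentials.* Enlarge $\Sigma_0$ to contain $\operatorname{supp}\chi$. Choose a compact smooth domain $Y$ and an open set $Y'$ with $\Sigma_0\subset Y'\Subset\operatorname{int}Y$, in the topology of $\Sigma$. After decreasing $c$, we have $I[\kappa]\ge c\kappa^2$ on all of $Y$.

Let $r$ be the distance from $\partial\Sigma$, and choose a product collar $\{r\le4\ell\}$ on which $\chi=1$. On this collar $\kappa$ equals $\kappa_0=(1-\sigma)^{-1}$.

Take $p_t,\Pi_t,T_t$ from Lemma 2.1. For small $\epsilon_0>0$ define
$$\Psi_t=\kappa\sum a_\alpha T_tN_\alpha+\sum\lambda_ip^i,$$
$$h_t^0=\sum a_\alpha\big(\langle T_tN_\alpha,\Pi_t\rangle+\epsilon_0\big),\qquad h_t=\kappa h_t^0+\sum\lambda_i\langle p^i,\Pi_t\rangle-\epsilon_0t.$$
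On $Y$, uniformly in $\sigma$ and $t$, we have $h_t=O(\kappa)$. The difference $h_t-\langle\Psi_t,\Pi_t\rangle$ is $O(\epsilon_0\kappa)$, and its gradient is $O(\epsilon_0\kappa^2)$. Moreover,
$$f:=-\partial_th_t=\epsilon_0-\langle\Psi_t,p_t\rangle\ge\epsilon_0.$$

Choose a compact smooth neighborhood $O\subset Y$ of $\operatorname{supp}\chi$ on which $\sum a_\alpha>0$. By the theorems of Sard and Fubini, we can fix an arbitrarily small $\epsilon_0$ such that, for almost every $t$, zero is a regular value of $h_t^0$ both on $O$ and on $\{r=2\ell\}$.

The right side of (b) equals $\int\mu(t)\,dt$, where
$$\mu(t)=\int_{K_t}(-\langle y,p_t\rangle)\prod(-\langle y,p^i\rangle)\,dy.$$
Choose a compact set $J\subset(0,d_K)$ of these regular parameters such that $\int_J\mu$ still exceeds the left side of (b).

*Step 2. The minimizers.* Let $\Omega_t\subset Y$ minimize (2.3) with potential $h_t$. Here perimeter is counted only in the manifold interior of $Y$. Since $h_t$ strictly decreases in $t$, comparison with unions and intersections shows that $\Omega_t$ increases in $t$.

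For $t\in J$, compare $\Omega_t$ with $O\cap\{h_t^0<0\}$. The latter set minimizes the contribution of $\kappa h_t^0$ on $O$, and all other terms of the potential are bounded. Hence
$$\operatorname{Area}(\partial\Omega_t)\le C_1,\tag{4.2}$$
with $C_1$ independent of $\sigma$ and of $t\in J$.

We claim that, for large $\kappa_0$ and all $t\in J$, the boundary $\partial\Omega_t$ is smooth and $C^1$-close to $\{h_t^0=0\}$ on $\{\ell\le r\le3\ell\}$. Work in a slightly larger part of the collar. The sets $\{\pm h_t^0>C/\kappa_0\}$ have uniformly smooth boundaries there. If $C$ is large, (2.4) shows that $\Omega_t$ contains the negative one and misses the positive one.

Given a competitor $\Omega'$, add the negative set and remove the positive set. By the divergence theorem, this raises its perimeter by at most a constant times $\operatorname{Vol}(\Omega'\triangle\Omega_t)$. The modified competitor differs from $\Omega_t$ only where $h_t$ is uniformly bounded. So $\Omega_t$ is $\Lambda$-minimizing there, with $\Lambda$ independent of $\kappa_0$. Theorem 2.3 and the compactness of $J$ prove the claim.

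*Step 3. Choosing a slice.* The function
$$M(t)=\int_{\Omega_t}\Theta(W)\prod\lambda_i^{-1}$$
is non-decreasing, and its total increase is at most the left side of (b). Let $C_2$ be $C_1$ times the maximum of its integrand on $Y$. Choose $\epsilon_1>0$ so that $\int_J(\mu-C_2\epsilon_1)\,dt$ exceeds the left side of (b). Then fix $\kappa_0$ large, in terms of all choices so far.

There is $t\in J$ at which $M$ and $\operatorname{Vol}(\Omega_t)$ are differentiable and
$$M'(t)+C_2\epsilon_1<\mu(t).\tag{4.3}$$
As $t'\downarrow t$, the boundaries $\partial\Omega_{t'}$ converge smoothly over compact subsets of the regular part of $\partial\Omega_t$, as non-negative normal graphs. Their heights, divided by $t'-t$, are locally bounded in $L^1$. They satisfy linear elliptic equations with convergent coefficients. So a subsequence converges locally smoothly to a function $w\ge0$.

Write $h=h_t$, and use primes for operators on the hypersurface. Differentiating $H+\partial_\nu F=-h$ gives
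$$\mathcal Lw=|\mathrm{II}|^2w+f,\qquad \mathcal L=-\Delta'_F-q,\qquad q=(\operatorname{Ric}-\nabla^2F)(\nu,\nu)-\partial_\nu h.\tag{4.4}$$
Since $f>0$, we have $w>0$. Fatou's lemma gives
$$\int w\,\Theta(W)\prod\lambda_i^{-1}\le M'(t).\tag{4.5}$$

Let $\Sigma'$ be the regular part of $\partial\Omega_t\cap Y'\cap\{r\ge2\ell\}$. Let $Z$ be the singular set of $\partial\Omega_t$ in $\overline{Y'}\cap\{r\ge2\ell\}$. It is compact and lies in $\{r>3\ell\}$. The following lemma is proved in the appendix.

**Lemma 4.2.** *For every $\epsilon_2>0$ there are smooth functions $F'$, $\lambda>0$, $u>0$ and $U\ge-\epsilon_2$ on $\Sigma'$ with $\int(\lambda^{-1}-w)_+\le\epsilon_2$ and*
$$S'_{F'}-2\lambda f-|\nabla'\log\lambda|^2\ge S_F+h^2-2\partial_\nu h+U.\tag{4.6}$$
*The function $u$ is bounded outside every neighborhood of $Z$. Both $u$ and $U-\frac14|\nabla'\log u|^2$ tend to $+\infty$ at $Z$.*

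*Moreover, for each small $r_0>0$ there is a neighborhood of $Z$ with the following property. Every unit speed path in $\Sigma'$ from $\{\operatorname{dist}(\cdot,Z)\ge r_0\}$ to that neighborhood has a subarc in $\{\operatorname{dist}(\cdot,Z)\le r_0\}$ on which*
$$-4y''\ge\big(4+\tfrac15|\nabla'\log u|^2\big)y$$
*has no positive solution.*

*Step 4. The new data.* Use the polytope $K_t$. Let $N'_\alpha$ and $p'^i$ be the orthogonal projections of $T_tN_\alpha$ and $p^i$ to $\Pi_t^\perp$. On $\Sigma'$ use the weight $F'$, the coefficients $a'_\alpha=\kappa a_\alpha$, and the restrictions of $W$ and the $\lambda_i$. Adjoin the vector $p_t$, with the function
$$\hat\lambda=\frac{\lambda}{1+\epsilon_1\lambda}\le\frac1{\epsilon_1}.$$
Inequality (4.6) remains true with $\hat\lambda$ in place of $\lambda$. Conditions (4.2), (4.3) and (4.5) give (b), if $\epsilon_2$ is small.

Let $\bar\Psi$ be the projection of $\Psi_t$ to $\Pi_t^\perp$. The new vector $\Psi$ is $\bar\Psi+\hat\lambda p_t$, and $\langle\bar\Psi,p_t\rangle\ge-f$. So (4.6) gives
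$$I'\ge S_F+h^2+\langle\bar\Psi,\bar\Psi\rangle-2\partial_\nu h-2\mathcal D'-\sum_i\big(|\nabla'\log\lambda_i|^2+\lambda_i^2\langle p'^i,p'^i\rangle\big)+W+U.$$
Replacing $h$ here by $\langle\Psi_t,\Pi_t\rangle$ costs at most $C\epsilon_0\kappa^2$. We then use three estimates, in which $\Psi$ and $\mathcal D$ are formed with the coefficients $\kappa a_\alpha$.

First, (2.1) gives
$$\langle\Psi_t,\Pi_t\rangle^2+\langle\bar\Psi,\bar\Psi\rangle=\langle\Psi_t,\Psi_t\rangle\ge\langle\Psi,\Psi\rangle.$$

Second, if $\xi'$ is a test map for $K_t$, then $N\mapsto(\langle T_tN,\Pi_t\rangle,\xi'(N'))$ is a test map for $K$, where $N'$ is the projection of $T_tN$. The trace norm of a block matrix is at least the sum of the trace norms of its diagonal blocks. Therefore
$$\Big|\sum\partial_\nu(\kappa a_\alpha)\langle T_tN_\alpha,\Pi_t\rangle\Big|+\mathcal D'\le\mathcal D.$$

Third, $\langle p^i,p^i\rangle=\langle p'^i,p'^i\rangle+\langle p^i,\Pi_t\rangle^2$, and
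$$2(\partial_\nu\lambda_i)\langle p^i,\Pi_t\rangle\le(\partial_\nu\log\lambda_i)^2+\lambda_i^2\langle p^i,\Pi_t\rangle^2.$$

Together these yield
$$I'\ge I[\kappa]-C\epsilon_0\kappa^2+U.\tag{4.7}$$
The constant $C$ depends only on the original data on $Y$. With $\epsilon_0$ and $\epsilon_2$ small, it follows that
$$I'\ge c\kappa^2/2\quad\text{everywhere},\qquad I'\ge I-1\quad\text{off }\operatorname{supp}\chi.\tag{4.8}$$

If $Z\ne\emptyset$, we make one further change. Multiply all $a'_\alpha$ by a cutoff in $\log u$, equal to $1$ for $\log u\le R$ and to $0$ for $\log u\ge R+1$. All the $\lambda_i$ and $\hat\lambda$ are bounded, so this lowers $I'$ by at most $C(1+|\nabla'\log u|)$, with $C$ independent of $R$. For large $R$ the change occurs only close to $Z$, where $U$ absorbs it. Thus (4.8) persists, and near $Z$ we have
$$a'_\alpha=0\text{ for all }\alpha,\qquad I'-W-(k-1)\ge4+\tfrac15|\nabla'\log u|^2.\tag{4.9}$$
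In particular (a) holds.

*Step 5. The remaining conditions.* First let $k\ge2$. On $\{r=2\ell\}$, the map $\Phi$ is homotopic through spacelike vectors to $h_t^0\Pi_t+\sum a_\alpha N'_\alpha$, by §2.1 and the smallness of $\epsilon_0$. Since zero is a regular value of $h_t^0$, the restriction to $\{h_t^0=0\}$ has odd degree as a map to the spacelike vectors of $\Pi_t^\perp$. By Step 2, the same holds on $\partial\Sigma'$. In particular $\Sigma'$ is non-empty.

Choose $\chi'$ to be a fixed function of $r$, equal to $1$ near $2\ell$ and supported in $r<3\ell$. On its support, $\sum a_\alpha N'_\alpha$ is spacelike, with norm bounded below independently of $\kappa_0$. For $\kappa'=(1-\sigma'\chi')^{-1}$, formulas (4.1) and (4.8) give there
$$I'[\kappa']\ge c\kappa_0^2/2+c'(\kappa'^2-1)\kappa_0^2-C\kappa'^2\kappa_0.$$
The constants are independent of $\kappa_0$, because $\hat\lambda\le1/\epsilon_1$. Since $\kappa_0$ was chosen large, (c) follows.

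For (d), take $\partial\Omega_t\cap\Sigma_0\cap\{r\ge2\ell\}$ and remove a small open neighborhood of $Z$. A path from $\partial\Sigma'$ that enters this neighborhood has the required subarc, by (4.9) and Lemma 4.2. A path that leaves $\Sigma_0$ can be prolonged backwards through the collar to $\partial\Sigma$. The old condition (d) then gives a subarc. It misses $\operatorname{supp}\chi$, since all $a_\alpha$ vanish on it. By (4.8), it serves for the new system.

Finally let $k=1$. We only need $\Sigma'\ne\emptyset$. Where all $a_\alpha$ vanish, (4.1) gives $S_F\ge I-W$, since $\langle p^i,p^j\rangle<0$. Also $S_F=-4y''/y$ for $y=e^{F/2}$. So (d) forces each component meeting $\partial\Sigma$ to be a compact arc in $\Sigma_0$.

By (c), one of these arcs has endpoints mapped to different components of the spacelike vectors. Thus $h_t^0$ has opposite signs near its two ends. By Step 2, the arc contains a point of $\partial\Omega_t$ with $r\ge3\ell$. QED

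## Appendix. A Proof of Lemma 4.2

The Gauss equation and $H+\partial_\nu F=-h$ give
$$S'_F=S_F+h^2-2\partial_\nu h-2q-|\mathrm{II}|^2.$$
Let $F'=F+\sum\vartheta_j\log u_j$, where $u_j>0$, $\vartheta_j\ge0$ and $\sum\vartheta_j=1$. Write $x_j=\nabla'\log u_j$. Then
$$S'_{F'}=S_F+h^2-2\partial_\nu h-|\mathrm{II}|^2+2\sum\vartheta_j\frac{\mathcal Lu_j}{u_j}+2\sum\vartheta_j|x_j|^2-\Big|\sum\vartheta_jx_j\Big|^2.\tag{A.1}$$
If $Z$ is empty, take $F'=F+\log w$, $\lambda=1/w$, $u=w$ and $U=0$.

Otherwise $d=k-1\ge7$, and $\mathcal H^{d-6}(Z)=0$. Choose a sequence of balls $B(z_j,r_j)$ centered on $Z$, with $\sum r_j^{d-6}<\infty$, such that those of radius less than any given positive number cover $Z$. Let $\rho_j$ be the ambient distance from $z_j$. For a fixed cutoff $\zeta$, equal to $1$ near $0$ and with small support, put
$$\psi=1+\sum r_j^{d-6}\zeta(\rho_j)\rho_j^{3-d}.$$
This function is smooth on $\Sigma'$, and integrable by the area estimates. For small $r_j$ it is at least $2^{3-d}r_j^{-3}$ on $B(z_j,2r_j)$. Hence $\psi\to\infty$ at $Z$.

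The mean curvature of $\Sigma'$ is bounded, so $\Delta'\rho_j=(d-|\nabla'\rho_j|^2)/\rho_j+O(1)$. Since $\nabla F$ and $q$ are also bounded,
$$\mathcal L\rho_j^{3-d}\ge(d-3)\rho_j^{1-d}-C\rho_j^{2-d}.$$
It follows that $\mathcal L\psi\ge R\psi-C_R$ for every $R$. Thus $\mathcal L\psi/\psi$ is bounded below and tends to $+\infty$ at $Z$.

For small $\epsilon>0$ set
$$u=w+\epsilon\psi,\qquad F'=F+\tfrac12\log w+(\tfrac12-\epsilon)\log u+\epsilon\log\psi,$$
$$\lambda=w^{-1/2}(u^{-1}+\epsilon)^{1/2-\epsilon}.$$
Then $\lambda^{-1}\le u^{1-\epsilon}\le w+\epsilon(\psi+1)$, which gives the integral bound.

The set where $\mathcal L\psi<0$ stays away from $Z$, and $w$ has a positive lower bound there. So (4.4) gives $\mathcal Lu/u\ge f/u-C\epsilon$. The weighted arithmetic–geometric mean inequality gives
$$2\lambda\le w^{-1}+(1-2\epsilon)u^{-1}+3\epsilon.$$
In (A.1), the term $-|\mathrm{II}|^2$ is cancelled by the contribution of $w$. Apply Jensen's inequality to the last square in (A.1) and to $|\nabla'\log\lambda|^2$. Since $f$ is bounded, we obtain (4.6) with
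$$U=2\epsilon\frac{\mathcal L\psi}{\psi}+(\tfrac12-\epsilon)\Big(1-\frac1{(1+\epsilon u)^2}\Big)|\nabla'\log u|^2-C\epsilon.$$
For small $\epsilon$ this proves all the assertions except the one about paths.

For that assertion, use the union of the balls $B(z_j,r_j)$ of sufficiently small radius. Suppose a path reaches one of them. Parametrize it backwards by arclength $s\in[0,T]$, starting in that ball and ending when its distance from $Z$ first equals $r_0$.

Suppose a positive solution $y$ exists on this subarc. Sturm comparison gives $T\le\pi$. Also, every Lipschitz function $\phi$ vanishing at both ends satisfies
$$\frac15\int_0^T((\log u)')^2\phi^2\le4\int_0^T\phi'^2.$$
Take $\phi=\sqrt s$ on $[r_j,T-r_0/2]$, and let it be linear on the two remaining intervals. The right side is at most $\log(1/r_j)+C$.

At $s=r_j$ we have $u\ge cr_j^{-3}$. At $s=T-r_0/2$ the distance from $Z$ is at least $r_0/2$, so $u\le C$. By the Cauchy–Schwarz inequality, the left side is at least $\frac95\log(1/r_j)-C$. These constants do not depend on the path or on $j$. For small $r_j$ this is a contradiction. QED
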